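# Inhomogeneous wave turbulence for quadratic Schrödinger systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider mass-resonant systems of quadratic Schrödinger equations on $\mathbb R^3$, with coupling $\varepsilon$ and Gaussian data whose spectrum varies in space on the scale $T=\varepsilon^{-2}$. We prove that the solution exists up to time $\delta T$, with $\delta$ independent of $\varepsilon$, and that its Wigner matrix converges to the solution of an inhomogeneous wave kinetic equation. This equation combines transport, three-wave collisions, and trivial-resonance terms of the type found by de Suzzoni, Stingo and Touati. To our knowledge, this is the first derivation of an inhomogeneous wave kinetic equation on the kinetic timescale from a deterministic nonlinear PDE. The Dyson series is summed without counting diagrams: we treat the equation as a rough differential equation for functions of the initial noise, and bound its driver by a random matrix inequality with no logarithmic loss.

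## 1 Introduction

### 1.1 Background and motivations

#### 1.1.1 Wave turbulence

Wave turbulence predicts that the spectrum of weakly interacting random waves obeys a Boltzmann-type equation [ZLF]. Rigorous work includes [LS] at equilibrium and [BGHS, CG] on times shorter than the kinetic time. Deng and Hani reached the kinetic time for the cubic Schrödinger equation with statistically homogeneous data [DH1], and then covered the lifespan of the kinetic solution [DH2].

In applications the spectrum usually depends on position, and the kinetic equation contains a transport term. Deriving it is the counterpart for waves of Lanford's theorem. Ampatzoglou, Collot and Germain [ACG] treated quadratic equations in this setting up to an arbitrarily small power below the kinetic time. The review [GLM] records this as the state of the art. Other inhomogeneous results add noise to the dynamics [HRST] or replace the nonlinearity by a Wick product [HSZ]. For quadratic models, see also [ST, Ma, Br].

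#### 1.1.2 Trivial resonances and collisions

De Suzzoni, Stingo and Touati [SST] studied two quadratic Klein–Gordon equations with homogeneous data. They showed that, up to time $\delta\varepsilon^{-2}$, the correlations follow a nonlinear equation generated by trivial resonances. See [Za] for a quintic system.

The model of [SST] has no three-wave resonances. When such resonances exist, $\varepsilon^{-2}$ is also the kinetic time, so collisions and trivial resonances should act together. We determine the resulting dynamics, with transport included.

#### 1.1.3 The model

Our basic example is the Hamiltonian three-wave system
$$
\begin{aligned}
i\partial_tu_1+\tfrac1{2m_1}\Delta u_1-Eu_1&=\varepsilon u_2u_3,\\
i\partial_tu_2+\tfrac1{2m_2}\Delta u_2&=\varepsilon u_1\bar u_3,\\
i\partial_tu_3+\tfrac1{2m_3}\Delta u_3&=\varepsilon u_1\bar u_2,
\end{aligned}
\qquad m_1=m_2+m_3. \tag{1.1}
$$
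It is the formal nonrelativistic limit of a quadratic Klein–Gordon system near a mass resonance.

#### 1.1.4 Presentation of the result

Theorem 1.1 derives the inhomogeneous kinetic equation for a class of systems containing (1.1), up to a fixed multiple of the kinetic time. The nonlinearity is local, and is neither truncated nor renormalized.

As in [DH1, SST], the multiple $\delta$ is small, and we do not reach the whole lifespan of the kinetic solution. The proof uses Galilean invariance, so it does not cover the Klein–Gordon dispersion relation.

### 1.2 The Schrödinger system

**The system.** With $D=-i\nabla$, we consider, for $\psi=(\psi_j)_{1\le j\le\mathsf n}$ on $\mathbb R\times\mathbb R^3$,
$$
\partial_t\psi_j+i\omega_j(D)\psi_j=\varepsilon\sum_{l,m}Q_{jlm}\bar\psi_l\bar\psi_m,
\qquad \omega_j(k)=\frac{|k|^2}{2\mu_j}+E_j. \tag{1.2}
$$
Here $\mu_j,E_j\in\mathbb R$ and $Q_{jlm}=Q_{jml}\in\mathbb C$. We assume that:

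- $\mu_j+\mu_l\ne0$ for all $j,l$;
- $E_j=E_l$ whenever $\mu_j=\mu_l$;
- $Q_{jlm}=0$ unless $\mu_j+\mu_l+\mu_m=0$.

Set $\mu=\operatorname{diag}(\mu_j)$. System (1.1) corresponds to $\psi=(\bar u_1,u_2,u_3)$ and $\mu=\operatorname{diag}(-m_1,m_2,m_3)$. No Hamiltonian structure is required.

**The resonances.** If $Q_{jlm}\neq0$ and $k_0+k_1+k_2=0$, then
$$
\Omega:=\omega_j(k_0)+\omega_l(k_1)+\omega_m(k_2)=\nu|\zeta|^2+E_j+E_l+E_m, \tag{1.3}
$$
where $\zeta=\mu_mk_1-\mu_lk_2$ and $\nu=-(2\mu_j\mu_l\mu_m)^{-1}$. The differences of the velocities $k_0/\mu_j$, $k_1/\mu_l$, $k_2/\mu_m$ are nonzero multiples of $\zeta$. In particular, when one momentum is fixed, $\zeta$ is an affine coordinate for the other two.

**The initial data.** Let $T=\varepsilon^{-2}$, and let $g$ be a standard circular $\mathbb C^{\mathsf n}$-valued white noise. Let $\mathsf a(X,k)\in C_c^\infty(\mathbb R^6)$ be a matrix commuting with $\mu$ and supported in $|k|\le R$. We take
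$$
\psi(0)=Ag,\qquad Af(x)=\frac1{(2\pi)^3}\iint e^{ik\cdot(x-y)}\mathsf a(y/T,k)f(y)\,dy\,dk. \tag{1.4}
$$
This field has size one on a region of diameter comparable to $T$.

**The profile.** Put $U(\tau)=e^{-iT\tau\omega(D)}$ and $u(\tau)=U(-\tau)\psi(T\tau)$. Then
$$
\partial_\tau u=\dot B(\tau)(u,u),\qquad
\dot B(\tau)(f,f')=\sqrt T\,U(-\tau)Q\big(\overline{U(\tau)f},\overline{U(\tau)f'}\big). \tag{1.5}
$$
The map $\dot B(\tau)$ is symmetric and real-bilinear. For $I=[s,t]$ define
$$
B_I=\int_I\dot B(\tau)\,d\tau,\qquad
C_I(f_1,f_2,f_3)=\int_I\dot B(\tau)\big(f_1,B_{[s,\tau]}(f_2,f_3)\big)\,d\tau.
$$

### 1.3 Statement of the main theorem

The rescaled Wigner matrix of $f$ is
$$
W_T[f](X,k)=\int e^{-ik\cdot y}f(TX+y/2)f(TX-y/2)^*\,dy.
$$
For matrices $W,W'$ commuting with $\mu$, and with $k_0=k$, $k_2=-k-k_1$, define
$$
\begin{aligned}
\mathcal G(W,W')_{jj'}(k)&=\frac2{(2\pi)^3}\sum_{l,m,l',m'}Q_{jlm}\bar Q_{j'l'm'}
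\int_0^\infty\!\!\int e^{i\sigma\Omega}\,\overline{W_{ll'}(k_1)W'_{mm'}(k_2)}\,dk_1\,d\sigma,\\
\mathcal S(W)_{jj'}(k)&=\frac4{(2\pi)^3}\sum_{l,m,m'}Q_{jlm}\bar Q_{lj'm'}
\int_0^\infty\!\!\int e^{i\sigma\Omega}\,\overline{W_{mm'}(k_2)}\,dk_1\,d\sigma.
\end{aligned}
$$
These operators are local in $X$. Set $\mathcal J(W,W')=\mathcal G(W,W')+\mathcal S(W)W'$. The kinetic equation, understood in Duhamel form, is
$$
(\partial_\tau+\mu^{-1}k\cdot\nabla_X)W=\mathcal J(W,W)+\mathcal J(W,W)^*,
\qquad W(0)=\mathsf a\mathsf a^*. \tag{1.6}
$$
We use the norm $\|W\|_{\mathcal W}=\sum_{|\beta|\le8}\|\langle k\rangle^4\partial_{X,k}^\beta W\|_{L^2}$.

**Theorem 1.1.** *There exist $\delta,c>0$, depending only on $\mu_j,E_j,Q$ and $\mathsf a$, such that the following holds as $\varepsilon\to0$.*

*(i) On an event $\mathcal E$ of probability at least $1-e^{-c(\log T)^2}$, problem (1.2), (1.4) has a unique solution $\psi\in C([0,\delta T];H^4)$.*

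*(ii) Equation (1.6) has a unique solution $W\in L^\infty([0,\delta];\mathcal W)$.*

*(iii) We have*
$$
\sup_{0\le\tau\le\delta}\big\|\mathbb E\big(\mathbf 1_{\mathcal E}W_T[\psi(T\tau)]\big)-W(\tau)\big\|_{L^2\cap L^\infty(\mathbb R^6)}\longrightarrow0.
$$

*(iv) Fix $\tau\in[0,\delta]$. For every Schwartz function $\phi$, $\int\phi\,W_T[\psi(T\tau)]\to\int\phi\,W(\tau)$ in probability. For every $X$, the field $y\mapsto\psi(T\tau,TX+y)$ converges in finite-dimensional distributions to the stationary circular Gaussian field with spectral measure $(2\pi)^{-3}W(\tau,X,k)\,dk$.*

**The effective dynamics.** Recall that $\int_0^\infty e^{i\sigma\Omega}d\sigma=\pi\delta_0(\Omega)+i\,\mathrm{p.v.}\,\Omega^{-1}$. For (1.1) with independent components, the principal values cancel and (1.6) is the classical three-wave kinetic system. Its first equation is
$$
\Big(\partial_\tau+\frac{k_1}{m_1}\cdot\nabla_X\Big)n_1
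=\frac1{(2\pi)^2}\int_{k_2+k_3=k_1}\delta_0(\Omega)\,(n_2n_3-n_1n_2-n_1n_3)\,dk_2.
$$
For general systems the principal value in $\mathcal S$ survives. It is the contribution of the trivial resonances. If $\Omega$ never vanishes, the right side of (1.6) reduces to $\mathcal S(W)W+W\mathcal S(W)^*$, which has the structure of the effective system in [SST].

### 1.4 Sketch of proof

**Approximate solution.** We measure a random field mainly by the operator norm of its derivative with respect to $g$. We show that $B_I$ and $C_I$ act on such fields with norms $O(|I|^{2/5})$ and $O(|I|^{4/5})$, uniformly in $T$. Davie's argument for rough differential equations [Da] then sums the Dyson series. Rough paths were applied to oscillatory Duhamel integrals by Gubinelli [Gu].

Pisier's inequality reduces these bounds to estimates for Gaussian matrices. The noncommutative Khintchine inequality is used in related ways in [Ka, BDH]. Here its logarithmic loss would prevent us from reaching the kinetic time. We remove the loss by comparison with a matrix in which short time intervals receive independent noises. Dispersion makes the two covariances close, and the inequality of Bandeira, Boedihardjo and van Handel [BBH] bounds the second matrix. This occupies Sections 2–4.

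**Exact solution.** The same estimates give a parametrix for the linearized equation, and Section 5 constructs the remainder.

**Dynamics of the correlations.** Once the series converges uniformly, only diagrams of fixed order matter. In Section 6, a determinant estimate shows that the fourth cumulant does not contribute.

**Notation.** We set $H=H^4$, $N=\lfloor(\log T)^2\rfloor$, $p_0=(\log T)^3$ and $\Lambda=NR$. We write $x\lessapprox y$ for $x\le C(\log T)^Cy$. The symbol $\|\cdot\|_p$ denotes the $L^p(\mathbb P)$ norm of a random vector or operator. Operators carry the operator norm unless stated otherwise. Time intervals lie in $[0,1]$.

## 2 Interaction tensors

### 2.1 Flattenings

We use the tensor norms of [DNY]. A *tensor* is a kernel in several variables in $\mathbb R^3$, called *legs*. A partition of the legs into two nonempty sets defines an operator between $L^2$ spaces, called a *flattening*. Let $\|\mathsf T\|$ be the largest norm of a flattening. We need two elementary facts.

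**(F1)** Contract two tensors along one leg. Each flattening of the result is a composition of flattenings of the factors, tensored with identities. To see this, orient the contracted leg from a factor having an input to a factor having an output. Thus $\|\cdot\|$ is submultiplicative.

**(F2)** If the kernel is $\mathsf m\,\delta_0(\sum\pm k_i)$, each flattening is a direct integral over the total momentum of one side. Its norm is bounded by the supremum of the $L^2$ norms of $\mathsf m$ on the fibres.

Conjugate (1.5) by $\langle D\rangle^4$ and take Fourier transforms. Up to constants and complex conjugation of arguments, each component of $\dot B(\tau)$ becomes a *vertex*
$$
\dot{\mathsf B}(\tau)=\sqrt T\,e^{iT\tau\Omega}\,\mathsf w\,\delta_0(k_0+k_1+k_2),
\qquad \mathsf w=\frac{\langle k_0\rangle^4}{\langle k_1\rangle^4\langle k_2\rangle^4}\lesssim1.
$$
Define $\mathsf B_I=\int_I\dot{\mathsf B}$ and
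$$
\mathsf C_{I,I'}=\iint_{\tau\in I,\ \tau'\in I',\ \tau'<\tau}\int
\dot{\mathsf B}(\tau)(k_0,k_1,k_*)\,\overline{\dot{\mathsf B}(\tau')(k_*,k_2,k_3)}\,dk_*\,d\tau'd\tau.
$$
The components of $C_I$ are finite sums of tensors $\mathsf C_I:=\mathsf C_{I,I}$. We call the vertex at time $\tau$ *upper* and the other one *lower*. Their component indices may differ, but agree on the common line. Primes refer to the lower vertex.

### 2.2 Exchange of one wave

**Lemma 2.1.** *Let $[\mathsf m]=\sum_{|\beta|\le4}\int\sup_{k',k''}|\partial_k^\beta\mathsf m(k,k',k'')|\,dk$. The operator*
$$
F\longmapsto\int e^{it\omega_j(k)}\mathsf m(k,k',k'')F(-k'-k,-k''-k)\,dk
$$
*has norm $\lesssim[\mathsf m]\langle t\rangle^{-3/2}$ on $L^2(\mathbb R^6)$.*

*Proof.* For $|t|\le1$ use Minkowski's inequality. Otherwise write $\mathsf m=\int e^{iy\cdot k}\mathsf m_y(k',k'')\,dy$, where $|\mathsf m_y|\lesssim[\mathsf m]\langle y\rangle^{-4}$. For the symbol $e^{iy\cdot k}$, the operator is, in physical space and up to a reflection, multiplication by a translate of the Schrödinger kernel. That kernel has modulus $C|t|^{-3/2}$. ∎

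An *exchange* consists of two vertices $\dot{\mathsf B}(\tau)$ and $\overline{\dot{\mathsf B}(\tau')}$, contracted along one line and flattened so that each vertex has one remaining leg on each side. The phases on the remaining legs are unitary multipliers. An exchange with amplitude $\mathsf m$ therefore has norm
$$
\lesssim[\mathsf m]\,\mathsf k(\tau-\tau'),\qquad \mathsf k(\tau)=T\langle T\tau\rangle^{-3/2}. \tag{2.1}
$$
If the contracted momentum is smoothly cut off at size $O(\Lambda)$, then $[\mathsf m]\lessapprox1$. For any $M$ disjoint intervals $I_a$, direct integration gives
$$
\int_{\mathbb R}\mathsf k\lesssim1,\qquad
\sum_a\int_{I_a}\int_{\mathbb R\setminus I_a}\mathsf k(\tau-\tau')\,d\tau'd\tau\lesssim(M/T)^{1/2}. \tag{2.2}
$$

### 2.3 Bounds on the tensors

**Lemma 2.2.** *For every $I$, $\|\mathsf B_I\|\lesssim(|I|+T^{-1})^{1/2}$ and $\|\mathsf C_I\|\lesssim|I|$. If $|I|,|I'|\ge T^{-1}$, then $\|\mathsf C_{I,I'}\|\lesssim(|I||I'|)^{1/2}$.*

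*Proof.* Choose $\chi\in C_c^\infty$ equal to one on a ball outside which $|\Omega|\gtrsim\langle\zeta\rangle^2$. The *resonant part* of a tensor is obtained by inserting $\chi$ at each vertex. The rest is its *nonresonant part*.

On $\operatorname{supp}\chi$, the image of $d\zeta$ under $\Omega$ has bounded density. By (F2) and Plancherel's theorem in time, the resonant part of $\mathsf B_I$ has norm $\lesssim|I|^{1/2}$. The nonresonant kernel is $O(T^{-1/2}\langle\zeta\rangle^{-2})$, so its norm is $O(T^{-1/2})$.

Consider the resonant part of $\mathsf C_{I,I'}$. For a flattening that isolates one leg, or that separates $\{0,1\}$ from $\{2,3\}$, the fibres have coordinates $(\zeta,\zeta')$. Plancherel's theorem in $(\tau,\tau')$ gives the bound $(|I||I'|)^{1/2}$. The other two flattenings are integrals of exchanges. Their amplitudes and derivatives are $O(\langle k_*\rangle^{-8})$, since all five momenta have comparable brackets. By (2.1), their norms are $\lesssim\min(|I|,|I'|)$.

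For the nonresonant part, split the time domain into the triangle over $J=I\cap I'$ and at most two rectangles. There are no rectangles when $I=I'$. On a rectangle, write $1-\chi\chi'=(1-\chi)+\chi(1-\chi')$ and use (F1). This gives $O(T^{-1/2}(|I|+|I'|)^{1/2})$.

On the triangle, first integrate in the time of the vertex with the larger $|\zeta|$. The double time integral, including its factor $T$, is $\lesssim|J|\max(\langle\zeta\rangle,\langle\zeta'\rangle)^{-2}$. By (1.3), the inputs satisfy
$$
\max_i\langle k_i\rangle\lesssim\max(\langle\zeta\rangle,\langle\zeta'\rangle)\min_i\langle k_i\rangle.
$$
The weighted kernel is therefore $\lesssim|J|\prod_{i=1}^3\langle k_i\rangle^{-2}$. Since $\langle k\rangle^{-2}\in L^2(\mathbb R^3)$, (F2) gives the bound $|J|$. ∎

**Lemma 2.3.** *Let $\mathsf T$ be $\mathsf B_I$ or $\mathsf C_{I,I'}$. Cut one of its time intervals into $M\le\sqrt T$ equal pieces, and write $\mathsf T=\sum_a\mathsf T_a$ accordingly. Assume all intervals have length at least $T^{-1}$. Let $S$ be one leg or, if the upper time of $\mathsf C_{I,I'}$ is cut, two of the legs $1,2,3$. Then, for $F_a\in L^2(k_S)$,*
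$$
\Big\|\sum_a\mathsf T_aF_a\Big\|_{L^2}\lesssim M^{-1/2}\Big(\sum_a\|F_a\|_{L^2}^2\Big)^{1/2}.
$$

*Proof.* By the preceding proof, the nonresonant parts and the resonant exchange flattenings of $\mathsf T_a$ have norm $O(1/M)$. Cauchy–Schwarz handles these terms.

It remains to treat the resonant part when $S$ is one leg or $S=\{2,3\}$. Fix the total momentum of $S$. Bound the $L^2$ norm on the output fibre by the $L^2$ norm in the resonance functions, using $\Omega$ alone when $S=\{2,3\}$. In these variables the summands are Fourier transforms of functions with disjoint time supports, so they are orthogonal. Each time domain has measure at most $1/M$, and Plancherel's theorem concludes. ∎

## 3 Gaussian estimates

### 3.1 A comparison principle

A *Gaussian matrix* means $Z=\sum_i\gamma_iA_i$, with independent standard circular Gaussians $\gamma_i$ and $\sum_i\|A_i\|_{\rm HS}^2<\infty$. We require its domain or its target to have dimension at most $T^K$, for a fixed $K$. Set
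$$
\sigma(Z)^2=\max(\|\mathbb EZ^*Z\|,\|\mathbb EZZ^*\|),\qquad
v(Z)=\sup_{\sum|c_i|^2\le1}\Big\|\sum_ic_iA_i\Big\|_{\rm HS},
$$
$$
d(Z,\tilde Z)^2=\big\|\mathbb E\,Z\otimes\bar Z-\mathbb E\,\tilde Z\otimes\bar{\tilde Z}\big\|.
$$
If $Z$ is obtained by inserting white noise in one leg of a tensor, then $\sigma(Z)$ is the larger of the two flattening norms obtained by assigning that leg to the rows or to the columns. The parameter $v(Z)$ is the norm of the flattening that isolates this leg.

For a centred Hermitian $n\times n$ matrix with jointly Gaussian entries, $n\ge2$, we have
$$
\mathbb E\|Z\|\le C\sigma\sqrt{\log n},\qquad
\mathbb E\|Z\|\le2\sigma+C(\sigma v)^{1/2}(\log n)^{3/4}. \tag{3.1}
$$
Here $\sigma^2=\|\mathbb EZ^2\|$, and $v^2$ is the norm of the covariance matrix of the entries. The first inequality is the noncommutative Khintchine inequality [LP]. The second is from [BBH].

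We also use Pisier's inequality [Pi]. If $F$ is a Banach-valued polynomial of $g$, $\mathrm dF$ is its real derivative, and $g'$ is an independent copy of $g$, then
$$
\|F-\mathbb EF\|_p\le\tfrac\pi2\|\mathrm dF(g)g'\|_p. \tag{3.2}
$$

**Lemma 3.1.** *Let $p\le p_0$, and let $Z,\tilde Z$ be Gaussian matrices between the same spaces.*

*(i) $\|Z\|_p\lessapprox\sigma(Z)$.*

*(ii) For every fixed $c>0$,*
$$
\|Z\|_p\lesssim\Theta:=\sigma(Z)+\sigma(\tilde Z)+T^c\big(v(\tilde Z)+d(Z,\tilde Z)\big).
$$

*Proof.* Up to an absolute factor, the Lipschitz constant of $\|Z\|$ as a function of the Gaussians is $\sup_{\|e\|=\|f\|=1}\|\langle e,Zf\rangle\|_2$. This is at most $\sigma(Z)$, and also at most $v(\tilde Z)+d(Z,\tilde Z)$. By Gaussian concentration, it suffices to bound $\mathbb E\|Z\|$.

We first reduce to finite matrices. Taking adjoints if necessary, assume that the domain has dimension $n_0\le T^K$. Let $P$ be the spectral projection of $\mathbb EZZ^*$ on $[\sigma(Z)^2/n_0,\infty)$. Its rank is at most $n_0^2$. For a unit vector $f$, the variable $\|(1-P)Zf\|$ has mean at most $\sigma(Z)$ and Lipschitz constant $O(\sigma(Z)/\sqrt{n_0})$. A net of size $C^{n_0}$ gives $\mathbb E\|(1-P)Z\|\lesssim\sigma(Z)$. We may thus replace $Z,\tilde Z$ by $PZ,P\tilde Z$, which increases none of the parameters. Part (i) now follows from (3.1).

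For (ii), pass to the Hermitian dilations, still denoted $Z,\tilde Z$, and take them independent. Their dimension $n$ is polynomial in $T$. Define
$$
\Delta(M)=\mathbb E\,ZMZ-\mathbb E\,\tilde ZM\tilde Z.
$$
This map has norm at most $\Theta^2$ on the Schatten classes $S_1$ and $S_\infty$. By circularity its off-diagonal blocks vanish, so its norm on $S_2$ is at most $T^{-2c}\Theta^2$.

Let $q=\lceil\log T\rceil$ and $r=2q-2$. Interpolation gives
$$
\|\Delta\|_{S_{r/l}\to S_{r/l}}\le\Theta^2e^{-2c\min(l,r-l)},\qquad0\le l\le r.
$$
The sum of these bounds over $l$ is $O(\Theta^2)$.

As in [BBH], set $Z_\theta=\sqrt\theta Z+\sqrt{1-\theta}\,\tilde Z$ and $m(\theta)=\mathbb E\operatorname{tr}Z_\theta^{2q}$. Gaussian integration by parts and Hölder's inequality give
$$
m'(\theta)=q\sum_{l=0}^r\mathbb E\operatorname{tr}\big(\Delta(Z_\theta^l)Z_\theta^{r-l}\big)
\lesssim q\Theta^2\,\mathbb E\operatorname{tr}Z_\theta^r
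\le q\Theta^2n^{1/q}m(\theta)^{1-1/q}.
$$
Since $n^{1/q}\lesssim1$, we obtain $m(1)^{1/q}\lesssim\|\tilde Z\|_{2q}^2+\Theta^2$. The second inequality in (3.1), together with concentration, gives $\|\tilde Z\|_{2q}\lesssim\Theta$. ∎

### 3.2 Application to the interaction tensors

In $\mathsf B_I$ or $\mathsf C_{I,I'}$, call leg $0$ the *row* and choose one input leg as the *column*. Restrict these two legs to subspaces of dimension at most $T^K$. Call the other legs *random*, and multiply each by $\vartheta(k/\Lambda)$, where $\vartheta$ is smooth, equals one on $|k|\le1$, and vanishes on $|k|\ge2$. In this subsection, $g,g'$ are independent scalar white noises inserted in the random legs.

**Proposition 3.2.** *For every interval $I$ of length $h$, and $p\le p_0$,*
$$
\|\mathsf B_I(g)\|_p\lesssim h^{2/5},\qquad\|\mathsf C_I(g,g')\|_p\lesssim h^{4/5}.
$$

*Proof.* We use Lemma 3.1(ii) with $c=10^{-3}$.

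**Step 1: short intervals.** Suppose $h\le T^{-c}$. All flattenings separating row from column have norm $\lessapprox h^{1/2}$ for $\mathsf B_I$ and $\lesssim h$ for $\mathsf C_I$. This follows from Lemma 2.2, except for $\mathsf B_I$ with $h<1/T$, where Schur's test gives $\lessapprox\sqrt T h$. Apply Lemma 3.1(i) once or twice. The logarithms are absorbed by $h^{-1/10}$.

**Step 2: one noise.** Suppose $|I|,|I'|\ge T^{-1/100}$. Let $Z$ be $\mathsf B_I(g)$, or let it be $\mathsf C_{I,I'}$ with $g$ in one random leg and the other random leg assigned to the rows or columns. We claim, respectively,
$$
\|Z\|_p\lesssim|I|^{1/2},\qquad\|Z\|_p\lesssim(|I||I'|)^{1/2}. \tag{3.3}
$$

Cut the time interval of the vertex carrying $g$ into $M=\lceil T^{1/10}\rceil$ equal pieces $I_a$. Write $Z=\sum_aZ_a(g)$, and put $\tilde Z=\sum_aZ_a(g_a)$ with independent noises $g_a$. Since $\sigma(\tilde Z)^2\le\sum_a\sigma(Z_a)^2$, Lemma 2.2 bounds both $\sigma$ parameters by the right side of (3.3). Lemma 2.3 gives $v(\tilde Z)\lesssim M^{-1/2}$.

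Moreover,
$$
Z_a=\int_{I_a}L(\tau)\big(\dot{\mathsf B}(\tau)(g)\otimes1\big)L'(\tau)\,d\tau,
\qquad\|L(\tau)\|\|L'(\tau)\|\lesssim1, \tag{3.4}
$$
where the vertex, possibly conjugated, has one input and one output. For $\mathsf C$, this is obtained by orienting the internal line opposite to the external leg of that vertex. The other vertex is then a flattening of some $\mathsf B_J$, by (F1).

Taking the expectation of $Z_a\otimes\bar Z_{a'}$ contracts the two noise legs and produces an exchange. By (2.1) and (2.2),
$$
d(Z,\tilde Z)^2=\Big\|\sum_{a\ne a'}\mathbb E\,Z_a\otimes\bar Z_{a'}\Big\|\lessapprox(M/T)^{1/2}.
$$
Lemma 3.1(ii) proves (3.3), and hence the assertion for $\mathsf B_I$.

**Step 3: two noises.** Let $h\ge T^{-c}$ and $Z=\mathsf C_I(g,g')$. If leg $1$ is random, let it carry $g$. Cut the upper time interval into $M=\lceil T^{1/200}\rceil$ equal pieces. Set
$$
Z_a=\mathsf C_{I_a,I}(g,g'),\qquad\tilde Z=\sum_a\mathsf C_{I_a,I}(g_a,g').
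$$
We apply Lemma 3.1(ii) conditionally on $g'$, and estimate its parameters in $L^p(g')$.

By (3.3), both $\sigma$ parameters are $O(h)$. The parameter $v(\tilde Z)$ is itself the norm of a Gaussian matrix in $g'$, whose two variance flattenings are covered by Lemma 2.3. Hence $\|v(\tilde Z)\|_p\lessapprox M^{-1/2}$. It remains to prove
$$
\|d(Z,\tilde Z)^2\|_{p/2}\lessapprox M^2T^{-1/8}. \tag{3.5}
$$

If $g$ is in leg $1$, then (3.4) holds with a matrix $\mathsf B_J(g')$, up to conjugation, as $L'(\tau)$. Its $L^p$ norm is $\lessapprox1$, and the argument of Step 2 proves (3.5).

Suppose instead that $g,g'$ are in legs $2,3$. Put $O_{aa'}(g')=\mathbb E_gZ_a\otimes\bar Z_{a'}$. In its mean, the two upper vertices are joined by a line carrying the multiplier
$$
C\int\overline{b_\tau(\Omega')}\,b_{\tau'}(\Omega')\,
\big|\mathsf w'\vartheta(k_2/\Lambda)\vartheta(k_3/\Lambda)\big|^2d\zeta',
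\qquad b_\tau(\Omega')=\sqrt T\int_{\inf I}^\tau e^{iTs\Omega'}ds.
$$
Here $\Omega'$ depends only on $\zeta'$, and $\int|b_\tau|^2d\zeta'\lesssim1$. The multiplier therefore has bounded derivatives in $k_*$, and is supported in $|k_*|\le4\Lambda$. By (2.1) and (2.2), $\|\sum_{a\neq a'}\mathbb EO_{aa'}\|\lessapprox(M/T)^{1/2}$.

For the fluctuation of $O_{aa'}$, use (3.2) and then Lemma 3.1(i) twice. We must estimate the contraction of $\mathsf C_{I_a,I}$ with $\overline{\mathsf C_{I_{a'},I}}$ along leg $2$. Both legs $1$ are inputs, both legs $0$ are outputs, and each leg $3$ may be on either side.

Cut $I_a$ into $\lceil T^{3/4}\rceil$ equal intervals $J$, and write
$$
\mathsf C_{I_a,I}=\mathsf C^{\rm near}+\mathsf C^{\rm far},\qquad\mathsf C^{\rm near}=\sum_J\mathsf C_J.
$$
Do the same for $I_{a'}$. Both parts have tensor norm $O(1)$ by Lemma 2.2. The exchange flattenings of $\mathsf C^{\rm far}$ are $\lessapprox T^{-1/8}$ by (2.2). If either factor is far, orient its leg $2$ opposite to its leg $3$. Then (F1) gives the bound $\lessapprox T^{-1/8}$.

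If both factors are near, fix the four times and orient each internal line opposite to the adjacent leg $3$. The two lower vertices form an exchange. Each upper vertex has norm $\lessapprox\sqrt T$ by Schur's test, and its time ranges over an interval of length at most $T^{-3/4}$. The result is $\lessapprox T^{-1/2}$. This proves (3.5). ∎

## 4 Convergence of the series

### 4.1 Random fields

A *field of degree $n$*, for $1\le n\le N$, is a homogeneous polynomial $u(g)$ of degree $n$ in $(g,\bar g)$ with Schwartz kernels, such that
$$
\operatorname{supp}\widehat{u(g)}\subset\{|k|\le nR\},\qquad u(e^{i\theta\mu}g)=e^{i\theta\mu}u(g).
$$
The second condition and the assumptions on the masses give
$$
\mathbb Eu=0,\qquad\mathbb E\,u\otimes v=0,\qquad[\mu,\mathbb E\,u\otimes\bar v]=0 \tag{4.1}
$$
for all fields $u,v$. The map $\dot B(\tau)$ preserves these properties and adds degrees.

Let $\mathsf Z$ be one of the six skew-adjoint operators $i\mu x_l$, $T\partial_l$. Mass resonance and the identity
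$$
U(\tau)\,i\mu x\,U(-\tau)=i\mu x-\tau T\nabla \tag{4.2}
$$
imply $\mathsf Z\dot B(f,f')=\dot B(\mathsf Zf,f')+\dot B(f,\mathsf Zf')$. Consequently the nine operations
$$
\mathcal D_{\mathsf Z}u=\mathsf Zu-\mathrm du(g)\mathsf Zg,\qquad u\longmapsto T^{-1}i\mu x_lu
$$
satisfy the Leibniz rule with respect to $B_I$ and $C_I$. Write $\mathcal D^\beta$ for a word of length $|\beta|$ in these operations, and define
$$
\|u\|_{(n)}=\sum_{|\beta|\le12}\|\mathrm d\mathcal D^\beta u\|_{p_0/n}
+T^{-3/2}\sum_{|\beta|\le24}\|\mathcal D^\beta u\|_{p_0/n}.
$$
The first sum uses the operator norm from $L^2$ to $H$, and the second uses the norm of $H$.

Each $\mathcal D^\beta(Ag)$ has the form (1.4), with a symbol bounded in $C_c^\infty$. Such operators have norm $O(1)$ and Hilbert–Schmidt norm $O(T^{3/2})$. By Gaussian concentration, $\|Ag\|_{(1)}\lesssim1$.

Call $(\beta,\beta')$ *admissible* if $|\beta|,|\beta'|\le12$ and $|\beta|+|\beta'|\le16$.

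### 4.2 Covariances

For an operator $\Gamma$ commuting with $\mu$, set
$$
\|\Gamma\|_*=T^{-3/2}\sum_{|\beta|\le8}\|\langle D\rangle^4(\operatorname{ad}_{\mathsf Z}^\beta\Gamma)\langle D\rangle^4\|_{\rm HS},
$$
where $\operatorname{ad}_{\mathsf Z}^\beta$ denotes iterated commutators with the six generators. By (4.2), conjugation by $U(\tau)$ is uniformly bounded for this norm.

Put $\rho(X,y)=\Gamma(TX+y,TX)$, and let the *symbol* $\gamma(X,k)$ be its Fourier transform in $y$. The commutators correspond to $\partial_k$ and $\partial_X$. Thus $\|\gamma\|_{\mathcal W}\lesssim\|\Gamma\|_*$, and Sobolev embedding and Cauchy–Schwarz give
$$
\int\|\rho(\cdot,y)\|_{W^{4,\infty}}dy+\int\|\gamma(\cdot,k)\|_{W^{4,\infty}}dk\lesssim\|\Gamma\|_*. \tag{4.3}
$$

**Lemma 4.1.** *If $u,v$ have degrees $n,n'$ and $(\beta,\beta')$ is admissible, then*
$$
\|\mathbb E\,\mathcal D^\beta u\otimes\overline{\mathcal D^{\beta'}v}\|_*\lesssim\|u\|_{(n)}\|v\|_{(n')}.
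$$

*Proof.* White noise is invariant under $e^{t\mathsf Z}$. Hence, for fields $f,f'$,
$$
[\mathsf Z,\mathbb E f\otimes\bar f']=\mathbb E\,\mathcal D_{\mathsf Z}f\otimes\bar f'+\mathbb E\,f\otimes\overline{\mathcal D_{\mathsf Z}f'}.
$$
After eight commutators the two words have total length at most $24$, so one has length at most $12$. The Gaussian Poincaré inequality bounds the covariance operator of $f$ by $C\|\mathrm df\|_2^2$. Expanding $f'$ in an orthonormal basis of $H$ then gives
$$
\|\mathbb Ef\otimes\bar f'\|_{H\otimes H}\lesssim\|\mathrm df\|_2\|f'\|_2.
$$
Apply this with the shorter word on $f$. ∎

We write $\circ$ for the pointwise product of integral kernels.

**Lemma 4.2.** *If $\|\Gamma\|_*,\|\Gamma'\|_*\le1$, the operators*
$$
(e^{-i\sigma\omega_l}\Gamma_{ll'})\circ e^{-i\sigma\omega_m},\qquad
(e^{-i\sigma\omega_l}\Gamma_{ll'})\circ(e^{-i\sigma\omega_m}\Gamma'_{mm'})
$$
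*have norm $\lesssim\langle\sigma\rangle^{-3/2}$ on $L^2$ and on $H$.*

*Proof.* We have $\Gamma=\int e^{-iy\cdot D}\rho(\cdot/T,y)\,dy$. The first operator equals
$$
\frac1{(2\pi)^3}\int e^{-i\sigma(\omega_l(k_1)+\omega_m(D-k_1))}\gamma_{ll'}(\cdot/T,k_1)\,dk_1. \tag{4.4}
$$
It is therefore bounded, by (4.3). It also equals $\int\mathsf M_y(D)\rho_{ll'}(\cdot/T,y)\,dy$, where
$$
\mathsf M_y(k)=\frac1{(2\pi)^3}\int e^{-iy\cdot k_1-i\sigma(\omega_l(k_1)+\omega_m(k-k_1))}dk_1.
$$
Since $\mu_l^{-1}+\mu_m^{-1}\ne0$, this Fresnel integral has modulus $C|\sigma|^{-3/2}$. Another use of (4.3) proves the first assertion.

Both bounds persist if $e^{-i\sigma\omega_m}$ is composed with a translation. Inserting the representation of $\Gamma'$ proves the second assertion. ∎

### 4.3 Multilinear estimates

**Proposition 4.3.** *For fields whose degrees have sum at most $N$,*
$$
\begin{aligned}
\|B_I(u,v)\|_{(n+n')}&\lesssim|I|^{2/5}\|u\|_{(n)}\|v\|_{(n')},\\
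\|C_I(u,v,w)\|_{(n+n'+n'')}&\lesssim|I|^{4/5}\|u\|_{(n)}\|v\|_{(n')}\|w\|_{(n'')}.
\end{aligned}
$$
*The constants are independent of $T$ and of the degrees.*

*Proof.* Normalize the fields and put $h=|I|$. For admissible $(\beta,\beta')$ let $f=\mathcal D^\beta u$ and $f'=\mathcal D^{\beta'}v$. Write $C_I(f,f')$ for the operator on $H$ obtained by filling any two input slots. We first prove
$$
\|B_I(f,\cdot)\|_{p_0/n}\lesssim h^{2/5},\qquad
\|C_I(f,f')\|_{p_0/(n+n')}\lesssim h^{4/5}. \tag{4.5}
$$
If $h\le T^{-4}$, this follows from the algebra property of $H$ and the bounds $\|f\|_{p_0/n},\|f'\|_{p_0/n'}\le T^{3/2}$. Assume $h\ge T^{-4}$.

*Reduction to finite matrices.* Functions with Fourier support in $|k|\le\Lambda$ and $\|\langle x\rangle f\|_H\le1$ lie within distance $\eta$ of a subspace of dimension $O((\Lambda/\eta)^3)$. Indeed, one can approximate $\langle k\rangle^4\hat f$ by its averages on small cubes.

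On unit vectors of this subspace, $B_I$ and $C_I$ give operators of bounded Hilbert–Schmidt norm, by Lemma 2.2. Each is within $\eta'$ of an operator of rank $O(\eta'^{-2})$. Take $\eta,\eta'$ to be suitable negative powers of $T$. We obtain a deterministic projection $P$, of rank at most $T^K$, such that
$$
\|C_I(f,f')-PC_I(f,f')P\|\le T^{-9}\|\langle x\rangle f\|_H\|\langle x\rangle f'\|_H,
$$
and similarly for $B_I$. Since $\|\langle x\rangle f\|_{p_0/n}\lesssim T^{5/2}$, and likewise for $f'$, these errors are $O(h)$. We use the compressed operators in the next paragraph.

*Fluctuations.* If $S$ is a real-linear contraction, white noise has the law of $Sg'+(1-SS^*)^{1/2}g''$. By Jensen's inequality, replacing $Sg'$ by white noise can only increase the expectation of a convex function.

Apply this conditionally on $g$ to $\langle D\rangle^4\mathrm df(g)/\|\mathrm df(g)\|$. Together with (3.2), $\mathbb Ef=0$ and Proposition 3.2, it proves the first bound in (4.5).

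For $C_I(f,f')-\mathbb EC_I(f,f')$, inequality (3.2) gives two terms of the same kind. The term $C_I(\mathrm df\,g',f')$ is bounded, in conditional moments, by $\|\mathrm df\|\,\mathsf N(f')$, where
$$
\mathsf N(f')=\|C_I(\vartheta(D/\Lambda)\langle D\rangle^{-4}g',f')\|_{L^{p_0}(g')}.
$$
This is a deterministic seminorm of $f'$. A second use of (3.2), Jensen's inequality and Proposition 3.2 gives $\|\mathsf N(f')\|_{p_0/n'}\lesssim h^{4/5}$. Hölder's inequality bounds the fluctuation.

*Means.* If $f,f'$ both enter the lower vertex, the mean vanishes by (4.1). Otherwise, up to unitary factors and complex conjugation, it is a sum of integrals $T\iint d\tau'd\tau$ of the first operator in Lemma 4.2, with $\sigma=T(\tau-\tau')$ and $\Gamma=U(\tau')\mathbb E(f\otimes\bar f')U(-\tau')$. Lemma 4.1 bounds it by $C\iint_{I^2}\mathsf k\lesssim h$. This proves (4.5).

Finally, apply the Leibniz rule. In the first sum defining $\|\cdot\|_{(n)}$, use (4.5) on the factors that do not carry $\mathrm d$. In the second sum, use it on all factors except the one with the longest word. The words concerned are admissible, and Hölder's inequality concludes. ∎

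### 4.4 Summation of the series

The next lemma is Davie's argument [Da] for a quadratic equation.

**Lemma 4.4.** *Let $y$ be a bounded solution of $y'=\dot{\mathbf B}(\tau)(y,y)$, in integral form, in a normed space. Assume the maps $\dot{\mathbf B}(\tau)$ are symmetric and uniformly bounded, and define $\mathbf B_I,\mathbf C_I$ as in Section 1.2. Suppose*
$$
\|y(\tau_0)\|\le L,\qquad\|\mathbf B_I\|\le L|I|^{2/5},\qquad\|\mathbf C_I\|\le L|I|^{4/5}.
$$
*Then $\|y(t)-y(s)\|\le L'|t-s|^{2/5}$ on $[\tau_0,\tau_0+\delta]$, where $\delta,L'>0$ depend only on $L$.*

*Proof.* Work on the maximal subinterval where $\|y\|\le2L$, and set
$$
R_{st}=y_t-y_s-\mathbf B_{st}(y_s,y_s)-2\mathbf C_{st}(y_s,y_s,y_s).
$$
For the midpoint $m$, and $z=y_m-y_s$, we have
$$
\begin{aligned}
R_{st}-R_{sm}-R_{mt}={}&\mathbf B_{mt}(z,z)+2\mathbf B_{mt}\big(y_s,2\mathbf C_{sm}(y_s,y_s,y_s)+R_{sm}\big)\\
&+2\mathbf C_{mt}(y_m,y_m,y_m)-2\mathbf C_{mt}(y_s,y_s,y_s).
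\end{aligned}
$$
We claim $\|R_{st}\|\le L_1|t-s|^{6/5}$. This holds on sufficiently short intervals, since $R_{st}=O(|t-s|^2)$. If it holds on both halves and $L_1\delta^{2/5}\le1$, the identity gives
$$
\|R_{st}\|\le(2^{-1/5}L_1+C(L))|t-s|^{6/5}.
$$
Choose $L_1=10C(L)$ and double the length repeatedly. The Hölder bound follows. For small $\delta$ it prevents $\|y\|$ from reaching $2L$. ∎

Define the Dyson terms by
$$
u_1=Ag,\qquad u_n(\tau)=\sum_{n'+n''=n}\int_0^\tau\dot B(s)(u_{n'},u_{n''})\,ds.
$$
Define those of the linearized flow by
$$
\Phi_0=\mathrm{Id},\qquad\Phi_n(\tau,\tau_0)=2\sum_{n'+n''=n}\int_{\tau_0}^\tau\dot B(s)\big(u_{n'}(s),\Phi_{n''}(s,\tau_0)\,\cdot\,\big)\,ds.
$$

**Corollary 4.5.** *There is $\delta>0$, independent of $T$, such that for $0\le\tau_0\le\tau\le\delta$,*
$$
\sum_{n=1}^N2^n\|u_n(\tau)\|_{(n)}+\sum_{n=1}^N2^n\|\Phi_n(\tau,\tau_0)\|_{p_0/n}\lesssim1.
$$
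*Moreover, $\|u_n(\tau)-u_n(\tau_0)\|_{(n)}\lesssim2^{-n}|\tau-\tau_0|^{2/5}$.*

*Proof.* Give sequences $(u_n)_{n\le N}$ the norm $\sum2^n\|u_n\|_{(n)}$. Let $\dot B$ act by adding degrees and discarding those above $N$. Proposition 4.3 verifies the hypotheses of Lemma 4.4.

Next adjoin sequences of operators, with norm $\sum_{n=0}^N2^n\|\Phi_n\|_{p_0/n}$, and use the symmetric product
$$
\big((u,\Phi),(v,\Psi)\big)\longmapsto\big(\dot B(u,v),\dot B(u,\Psi)+\dot B(v,\Phi)\big).
$$
The additional bounds are exactly (4.5). Apply Lemma 4.4 with initial value $(u(\tau_0),\mathrm{Id})$, decreasing $\delta$ if necessary. ∎

## 5 Fixed point argument

Put $u^{\rm ap}=\sum_{n\le N}u_n$ and $\Phi=\sum_{n\le N}\Phi_n$. Then
$$
\partial_\tau u^{\rm ap}=\dot B(u^{\rm ap},u^{\rm ap})-\mathfrak S,\qquad
\partial_\tau\Phi=2\dot B(u^{\rm ap},\Phi\,\cdot)-\mathfrak E.
$$
The errors consist of products of total degree between $N+1$ and $2N$. With $q=p_0/(2N)\ge\frac12\log T$, Corollary 4.5 gives, uniformly in time,
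$$
\|\Phi\|_q\lesssim1,\qquad\|u^{\rm ap}\|_q\lesssim T^{3/2},\qquad
\|\mathfrak S\|_q+\|\mathfrak E\|_q\lesssim T^{7/2}2^{-N}.
$$
By Markov's inequality, the event $\mathcal E$ defined by
$$
\|\Phi\|_{L^4_{\tau,\tau_0}}\le T,\qquad\|u^{\rm ap}\|_{L^2_\tau H}\le T^2,\qquad
\|\mathfrak S\|_{L^2_\tau H}+\|\mathfrak E\|_{L^2_{\tau,\tau_0}}\le2^{-N/2}
$$
has probability at least $1-e^{-c(\log T)^2}$.

Seek a solution $u=u^{\rm ap}+r$, with $r(\tau)=\int_0^\tau\Phi(\tau,s)f(s)\,ds$. Equation (1.5) becomes
$$
f=\mathfrak S+\int_0^\tau\mathfrak E(\tau,s)f(s)\,ds+\dot B(r,r).
$$
On $\mathcal E$ we have $\|r\|_{L^4_\tau H}\le T\|f\|_{L^2_\tau H}$. The last term is thus a quadratic map on $L^2_\tau H$ of norm $O(T^{5/2})$. Since $2^{-N}$ is smaller than every power of $T$, the right side is a contraction on the ball of radius $2^{1-N/2}$.

Integrating $\partial_\tau r=2\dot B(u^{\rm ap},r)+\dot B(r,r)+\mathfrak S$ gives
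$$
\sup_{\tau\le\delta}\|u-u^{\rm ap}\|_H\le2^{-N/3}\quad\text{on }\mathcal E. \tag{5.1}
$$
Uniqueness in $C_tH$ follows from the algebra property. This proves Theorem 1.1(i).

## 6 The kinetic limit

### 6.1 Analysis of the kinetic equation

Set $\|F\|_0=\|\langle k\rangle^2F\|_{L^2(\mathbb R^6)}$.

**Lemma 6.1.** *We have $\|\mathcal J(W,W')\|_0+\|\mathcal J(W',W)\|_0\lesssim\|W\|_0\|W'\|_{\mathcal W}$.*

*Proof.* Fix $X$ and $\sigma$. For $\sigma\le1$, use Young's inequality and $\|F\|_{L^1_k}\lesssim\|\langle k\rangle^2F\|_{L^2_k}$.

For $\sigma\ge1$, the momentum integral in $\mathcal G$ is, up to a unimodular factor, the Fourier transform of a product of two free waves. Put the wave with data $\check W$ in $H^2$. The other has $W^{2,\infty}$ norm $\lesssim\sigma^{-3/2}\|\check W'\|_{W^{2,1}}$.

In $\mathcal S$, one wave is the Schrödinger kernel. The integrand of $\mathcal S(W)$ thus has $L^2_k$ norm $\lesssim\sigma^{-3/2}\|W\|_{L^2_k}$. The Fresnel integral in Lemma 4.2 bounds the integrand of $\mathcal S(W')$ in $L^\infty_k$ by $C\sigma^{-3/2}\|\check W'\|_{L^1}$.

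Finally, $\|W'\|_{\mathcal W}$ controls $\|\check W'\|_{W^{2,1}}$ and $\|\langle k\rangle^2W'\|_{L^\infty_k}$ uniformly in $X$. Integrate in $\sigma$ and take the $L^2_X$ norm. ∎

Transport preserves $\|\cdot\|_0$. Gronwall's lemma therefore gives uniqueness in Theorem 1.1(ii).

### 6.2 Diagrams of fixed order

Constants in this subsection may depend on the order.

Expand the Dyson terms into binary trees, and expectations into Wick pairings of their leaves. Each vertex $v$ contributes $\sqrt T e^{i\varsigma_vT\tau_v\Omega_v}$, where $\varsigma_v=\pm1$ records complex conjugation.

The Fourier kernel of $AA^*$ is $T^3F(T(k-k'),k,k')$, with $F$ Schwartz. For each of the $m$ pairs of leaves, use the variables $k$ and $q=T(k-k')$. The Jacobian cancels the factor $T^3$, and leaves an amplitude bounded in the Schwartz class.

At fixed times and fixed $q$, the phase is a quadratic polynomial in the $k$ variables. Its quadratic part consists of three copies, one for each coordinate, of $T\mathsf Q(\tau)$, where
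$$
\mathsf Q(\tau)=\mathsf Q_0+\sum_v\varsigma_v\nu_v\tau_v\zeta_v^2.
$$
The $\zeta_v$ are linear forms on $\mathbb R^m$. The bounded form $\mathsf Q_0$ accounts for any free propagators applied at the roots.

Let $P(\tau)=\det(1+iT\mathsf Q(\tau))$. Diagonalize $\mathsf Q(\tau)$ and use the dispersive estimate in the directions where $T\mathsf Q$ has an eigenvalue of modulus at least one. A diagram with $V$ vertices is then bounded by
$$
CT^{V/2}\int|P(\tau)|^{-3/2}d\tau, \tag{6.1}
$$
with integration over its time domain.

**Lemma 6.2.** *For a connected diagram, the forms $\zeta_v$ have rank at least $m-1$, and*
$$
\int_{[0,1]^V}|P|^{-1}d\tau\lessapprox T^{1-m}.
$$

*Proof.* If all $\zeta_v$ vanish, the three velocities at each vertex agree. By connectedness all velocities agree. The common kernel therefore has dimension at most one.

Choose $m-1$ independent forms. The function $P$ is affine in each $\tau_v$, and $|P|\ge1$ for all real times. If $\zeta_v\ne0$, the coefficient of $\tau_v$ is a nonzero constant times $TP'$, where $P'$ is the analogous determinant on $\ker\zeta_v$. Hence
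$$
\int_0^1|P|^{-1}d\tau_v\lesssim\frac{\log T}{T|P'|}.
$$
Repeat with the remaining chosen forms, which stay independent on $\ker\zeta_v$. ∎

### 6.3 Closure of the hierarchy

We use the first two equations of the cumulant hierarchy; compare [LM]. The identities below are understood degree by degree in the Dyson expansion.

Let $\Gamma(t)=\mathbb E\,\psi(t)\otimes\bar\psi(t)$. Then
$$
\partial_t\Gamma+i[\omega,\Gamma]=\mathcal I+\mathcal I^*,\qquad
\mathcal I_{jj'}(x,x')=\varepsilon\sum Q_{jlm}\mathbb E\big(\bar\psi_l(x)\bar\psi_m(x)\bar\psi_{j'}(x')\big).
$$
The third moment vanishes initially. Apply Duhamel's formula to it, and split the resulting fourth moments into products of covariances and a cumulant. By (4.1),
$$
T\mathcal I(t)=\int_0^t\big(\mathsf G_\sigma+\mathsf S_\sigma\Gamma\big)e^{i\sigma\omega}\,d\sigma+\mathcal R(t). \tag{6.2}
$$
Here $\mathcal R$ contains the fourth cumulant, every $\Gamma$ in the integral is evaluated at $t-\sigma$, and
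$$
\begin{aligned}
(\mathsf G_\sigma)_{jj'}&=2\sum Q_{jlm}\bar Q_{j'l'm'}\,
\overline{(e^{-i\sigma\omega_l}\Gamma_{ll'})\circ(e^{-i\sigma\omega_m}\Gamma_{mm'})},\\
(\mathsf S_\sigma)_{jj'}&=4\sum Q_{jlm}\bar Q_{lj'm'}\,
\overline{e^{-i\sigma\omega_l}\circ(e^{-i\sigma\omega_m}\Gamma_{mm'})}.
\end{aligned}
$$

Fix $j,j'$ with equal masses. We test this entry on the wave packets
$$
\varphi_\tau=e^{-iT\tau\omega_j}\varphi_0,\qquad
\varphi_0(x)=(\pi T)^{-3/4}e^{ik\cdot x-|x-TX|^2/(2T)}.
$$

**Lemma 6.3.** *For $\phi\in C_c^\infty(\mathbb R^6)$, each term of fixed degree in*
$$
\int\phi(X,k)\int_0^\tau\langle\varphi_s,\mathcal R_{jj'}(Ts)\varphi_s\rangle\,ds\,dX\,dk
$$
*tends to zero.*

*Proof.* The operator $\int\phi\,\varphi_0\otimes\bar\varphi_0\,dX\,dk$ has Fourier kernel $F_T(T(k-k'),k+k')$, with $F_T$ bounded in the Schwartz class. In each diagram, its first argument is a signed sum of the variables $q$. Thus (6.1) applies, with $\mathsf Q_0=0$.

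Regard this operator as a line joining the two roots. We obtain a connected cubic graph with $2r$ vertices and $m=r+1$ pairs of leaves. Every edge joins vertices of opposite signs. The space $\mathbb R^m$ is the space of edge labels whose sum at each vertex is zero. By (1.3), the contributions of the two ends of each edge cancel when all times are equal:
$$
\mathsf Q(1,\dots,1)=0. \tag{6.3}
$$

Let $v,v'$ be the two vertices introduced in deriving (6.2). On the time domain,
$$
\tau_v\ge\tau_{v'}\ge\tau_w\quad\text{for all other vertices }w. \tag{6.4}
$$
Two of the four trees in the cumulant are attached to $v$, and two to $v'$. A cumulant retains only pairings that connect all four trees. There is therefore a cycle through $v$ that avoids $v'$. Label its edges alternately by $1$ and $-1$, and all other edges by zero. This gives $\zeta_v\ne0$ and $\zeta_{v'}=0$. Thus $\zeta_v$ is not a multiple of $\zeta_{v'}$.

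Put $\kappa=1/(2r+2)$. By Lemma 6.2, the region $|P|\ge T^\kappa$ contributes $\lessapprox T^{-\kappa/2}$ to (6.1). On its complement,
$$
\|\mathsf Q(\tau)\|\le\eta:=T^{\kappa-1}.
$$
We claim that this region has volume $O(\eta^{r+1})$ under (6.4).

The claim is immediate if the squares $\zeta_w^2$ span a space of dimension at least $r+1$. Otherwise, choose $r$ independent forms, as Lemma 6.2 allows. Every $\zeta_w^2$ is a combination of their squares, so every $\zeta_w$ is a multiple of one of them. By (6.3), each of these $r$ directions contains at least two nonzero forms. There are only $2r$ vertices. Each direction therefore contains exactly two, and their coefficients in $\mathsf Q$ are opposite.

The bound $\|\mathsf Q\|\le\eta$ now forces the times in each of these $r$ pairs to agree within $O(\eta)$. The partner of $v$ is not $v'$. Hence (6.4) forces the further independent condition $|\tau_v-\tau_{v'}|\lesssim\eta$. This proves the claim.

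Since $|P|\ge1$, the remaining contribution is $O(T^r\eta^{r+1})=O(T^{-1/2})$. ∎

### 6.4 Final comparison

**Convergence at each degree.** Let
$$
\Gamma^{(n)}(\tau)=\sum_{n'+n''=n}\mathbb E\,U(\tau)u_{n'}(\tau)\otimes\overline{U(\tau)u_{n''}(\tau)},
$$
and let $\gamma_T^{(n)}$ be its symbol. Lemma 4.1 and Corollary 4.5 give
$$
\|\Gamma^{(n)}\|_*+\|\gamma_T^{(n)}\|_{\mathcal W}+\|X\gamma_T^{(n)}\|_{L^2}\lesssim2^{-n}. \tag{6.5}
$$
For the last term, use the operation $T^{-1}i\mu x$ and (4.2).

These symbols are equicontinuous in time with values in $L^2$. This follows from the Hölder bound in Corollary 4.5 and the identity
$$
T[\omega,\Gamma]=(2\mu)^{-1}\big(D\cdot[TD,\Gamma]+[TD,\Gamma]\cdot D\big).
$$
By compactness and interpolation, along a subsequence every $\gamma_T^{(n)}$ converges in $C_\tau(L^2\cap L^\infty)$ to a limit $W^{(n)}$, with $\|W^{(n)}\|_{\mathcal W}\lesssim2^{-n}$. The Wigner matrix has the same limit: it is obtained by replacing $\rho(X,y)$ with $\rho(X-y/(2T),y)$, which changes the symbol by $O(1/T)$ in $L^2$ and preserves the bound in $\mathcal W$.

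We now identify $W^{(n)}$. For bounded continuous $\mathsf m$ and bounded Lipschitz $f$,
$$
\mathsf m(D)\varphi_\tau=\mathsf m(k)\varphi_\tau+o(1),\qquad
f(x/T)\varphi_\tau=f(X+\tau k/\mu_j)\varphi_\tau+o(1)
$$
in $L^2$. The second statement is uniform on bounded sets of Lipschitz functions.

For fixed $\sigma$, formulas (4.3) and (4.4) express the operators in (6.2) as uniformly convergent superpositions of products of such multipliers. Their action on $\varphi_\tau$ therefore converges to multiplication by the $\sigma$-integrand of $\mathcal J$. Lemma 4.2 provides the integrable majorant $C\langle\sigma\rangle^{-3/2}$, and Lemma 6.3 removes $\mathcal R$. We obtain, in Duhamel form,
$$
(\partial_\tau+\mu^{-1}k\cdot\nabla_X)W^{(n)}
=\sum_{n'+n''=n}\Big(\mathcal J(W^{(n')},W^{(n'')})+\mathcal J(W^{(n')},W^{(n'')})^*\Big).
$$
The initial value is $\mathsf a\mathsf a^*$ for $n=2$, and zero otherwise.

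This recursion determines the limits, so no subsequence is needed. By (6.5) and Lemma 6.1, $W=\sum_nW^{(n)}$ solves (1.6). This completes the proof of (ii).

**Proof of (iii).** The covariance of $u_n$ and $u_{n'}$ is $O(2^{-n-n'})$ in $\|\cdot\|_*$. Dominated convergence gives (iii) for $U(\tau)u^{\rm ap}$, without the indicator. The Wigner transform is a bounded sesquilinear map from $L^2\times L^2$ to $L^2\cap L^\infty$. By (5.1), passing to the exact solution on $\mathcal E$ costs at most
$$
CT^3\big(2^{-N/3}+\mathbb P(\mathcal E^c)^{1/2}\big)\longrightarrow0.
$$

**Proof of (iv).** Each entry of $\int\phi\,W_T[f]$ is $T^{-3}$ times a quadratic form that is uniformly bounded on $L^2$. For $f=U(\tau)u^{\rm ap}$, the Poincaré inequality bounds its variance by
$$
CT^{-6}\|u^{\rm ap}\|_4^2\|\mathrm du^{\rm ap}\|_4^2\lesssim T^{-3}.
$$
Together with (iii) and (5.1), this proves convergence in probability.

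For local Gaussianity, first truncate the series at a fixed degree $n_0$. By the Poincaré inequality and $H\subset L^\infty$, the omitted terms of $u^{\rm ap}$ change each point value by $O(2^{-n_0})$ in $L^2(\mathbb P)$.

A cumulant of $b\ge3$ point values of the truncated field, or of their conjugates, is a finite sum of connected diagrams. A diagram with $V$ vertices has $m=(V+b)/2$ pairs of leaves. By (6.1) and Lemma 6.2, it is
$$
\lessapprox T^{V/2+1-m}=T^{1-b/2}\longrightarrow0.
$$
Every subsequential limit of the truncated field is therefore Gaussian, and it is centred and circular by (4.1). Let $n_0\to\infty$. Convergence of the symbols identifies the covariance, and (5.1) transfers the result to $\psi$. This completes the proof of Theorem 1.1. ∎
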